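\documentclass[a4paper,UKenglish,cleveref,numberwithinsect]{lipics-v2021}
\nolinenumbers
\usepackage{booktabs,amssymb,mathtools}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\bal}{\mathsf{bal}}
\newcommand{\Kin}{K_{\mathsf{in}}}
\newcommand{\Kout}{K_{\mathsf{out}}}

\title{Reachability for nested stacks and counters: The decidability border for graph monoids}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Valence automata over graph monoids are a common generalization of vector addition systems with states (VASS), pushdown automata, and their combinations. The storage is specified by a finite graph. Reachability is known to be undecidable if this graph, with loops removed, contains an induced cycle or path on four vertices. The remaining graphs describe storage obtained by repeatedly building stacks and adding counters. For these, decidability was known only in special cases, most recently for pushdown VASS.

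We prove that reachability is decidable for all remaining graphs, which completes the classification. In particular, it is decidable for recursive programs with global and local counters in arbitrarily nested scopes. We show that non-reachability always has a certificate consisting of semilinear relations. The proof does not use the decidability of reachability in VASS or pushdown VASS.
\end{abstract}

\section{Introduction}

Vector addition systems with states (VASS) are finite automata with counters over the natural numbers that cannot be tested for zero. Their reachability problem is decidable~\cite{Mayr,Kosaraju,Lambert}, but small changes to the model can destroy this. For instance, Baumann, Madnani, Mazowiecki and Zetzsche~\cite{Monus} consider \emph{monus semantics}, where a decrement at zero leaves the counter at zero. They show that reachability stays decidable in this semantics and becomes undecidable when it is mixed with the classical one. Among the open problems they recall is reachability for VASS with a pushdown stack, which has since been shown decidable~\cite{GKM}. Behind such results lies a general question: which combinations of stacks and counters have decidable reachability?

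\emph{Valence automata over graph monoids} make this question precise~\cite{Zetzsche}. The storage is given by a graph. A vertex is a counter, ranging over $\Z$ if the vertex has a loop and over $\N$ otherwise. Adjacent counters are independent, while operations on non-adjacent counters must be well nested. Thus a clique gives a VASS, two isolated vertices give a stack, and a $4$-cycle gives two stacks.

Zetzsche~\cite{Zetzsche} proved undecidability for all graphs that, ignoring loops, contain an induced $4$-cycle $C_4$ or an induced path $P_4$ on four vertices. He proved decidability for the other graphs, provided that they cannot realize a pushdown VASS. The case he left open consists of storage built by alternating two operations: form a stack whose entries are configurations of previously built storage, and add counters next to it. This generalizes both pushdown VASS and VASS with nested zero tests~\cite{Reinhardt}. A simple example is a recursive program with global counters in which every procedure call also has its own local counters, which must be zero on return. To our knowledge, decidability was open already for this example.

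\subparagraph*{Contribution I: The decidability border.}
We prove that reachability is decidable for \emph{every} graph without an induced $C_4$ or $P_4$ (\cref{thm:main}). Together with Zetzsche's undecidability result, this settles the problem for all graph monoids; see \cref{table-results}. We obtain no upper bound on the complexity.

\subparagraph*{Contribution II: Semilinear certificates.}
We derive this from a theorem on VASS controlled by a language. Start with the finite languages, and close under adding a counter and under context-free recursion with right-hand sides from the class itself. Reachability along any resulting language is decidable (\cref{thm:control}). The reason is that every semilinear property of such a recursion is implied by a semilinear inductive invariant (\cref{thm:invariant}). It also follows that monus counters can be added to any of the decidable storage mechanisms (\cref{cor:monus}).

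\subparagraph*{Key technical ideas.}
We carry two properties through the construction of the language. \emph{Tameness} says that its reachability relations are asymptotically semilinear. \emph{Stability} says that the relations assigned to its letters can be enlarged to semilinear ones without violating a given semilinear property. Adding a counter clearly preserves both, so the work lies in recursion.

For tameness, we take a minimal counterexample and show that its derivation trees must branch. Branching lets one call pass a surplus to a sibling, and then only the total effect of a derivation matters. For stability, we assume that ever better approximations all yield spurious derivations. From these we extract an infinite branch along which the error recedes, and a single genuine context that repairs it.

\subparagraph*{Related work.}
For graphs in which every vertex has a loop, the classification is due to Lohrey and Steinberg~\cite{LohreySteinberg}. Pushdown VASS were solved by Bizi\`ere and Czerwi\'nski in dimension one~\cite{BC} and by Guttenberg, Keskin and Meyer in general~\cite{GKM}. The latter is the closest earlier result, and it also treats branching and non-branching recursion separately. The mechanisms considered here were known to have an amalgamation property~\cite{ASSZ}, which by itself does not decide reachability.

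Several of our tools are adaptations. Tame sets are a relative version of Leroux's almost semilinear sets~\cite{Leroux}, phrased with a density notion close to that of~\cite{GRE}. The dimension argument in \cref{lem:dim,prop:star-stable} is Leroux's. \Cref{prop:star-tame} follows the classical decomposition technique~\cite{Mayr,Kosaraju,Lambert}, with a rank in the style of Leroux and Schmitz~\cite{LerouxSchmitz}. Iteration of monotone relations also underlies the work on nested zero tests~\cite{Reinhardt,GCL}. Bizi\`ere, Leroux and Sutre introduced forward-only constructions of semilinear invariants and solved reachability for branching VASS with such invariants~\cite{BLSa,BLSb}. The final step of our construction is in that spirit. The main new arguments are \cref{prop:rec-tame,prop:rec-stable}.

\subparagraph*{Organization.}
\Cref{sec:results} defines the models and states the results. \Cref{sec:tame} introduces tame sets, and \cref{sec:star} treats the iteration of a single relation. \Cref{sec:rec-tame,sec:rec-stable} show that recursion preserves tameness and stability. \Cref{sec:decide} proves the main results.

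\section{Nested stacks and counters: Main results}\label{sec:results}

We write $x[i]$ for the $i$-th coordinate of a vector, $x|_K$ for its restriction to a set $K$ of coordinates, and $\ee_i$ for unit vectors. Vectors indexed by $K$ are padded with zeros when needed. Finite sets, such as sets of states, are identified with sets of natural numbers. A subset of $\Z^n$ is \emph{semilinear} if it is a finite union of \emph{linear} sets $b+\N p_1+\dots+\N p_r$. These are effectively the Presburger-definable sets~\cite{GS}.

\subparagraph*{Graph monoids.}
Let $\Gamma$ be a finite undirected graph, possibly with loops, and let $\Gamma^-$ be $\Gamma$ without its loops. The alphabet $\Sigma_\Gamma$ has letters $a_v,\bar a_v$ for each vertex $v$. The monoid $\MM\Gamma$ is the quotient of $\Sigma_\Gamma^*$ by the equations $a_v\bar a_v=\varepsilon$ and $xy=yx$, the latter for all $x\in\{a_v,\bar a_v\}$ and $y\in\{a_w,\bar a_w\}$ with $v,w$ adjacent. A vertex with a loop is adjacent to itself. A single vertex yields $\Z$ if it has a loop, and the bicyclic monoid $\B$ otherwise. Let $W_\Gamma$ be the set of words that equal $1$ in $\MM\Gamma$.

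\smallskip
The \emph{reachability problem for $\Gamma$}, also called the emptiness problem for valence automata over $\MM\Gamma$:
\begin{description}
\item[Given] A finite automaton $\mathcal A$ over $\Sigma_\Gamma$.
\item[Question] Does $\mathcal A$ accept a word in $W_\Gamma$?
\end{description}

\subparagraph*{Controlled counters.}
A relation $R$ on $\N^d$ is \emph{monotone} if $(u,v)\in R$ implies $(u+w,v+w)\in R$ for all $w\in\N^d$. The same definition applies to relations on $Q\times\N^d$ with $Q$ finite, where adding $w$ leaves the state unchanged. An \emph{interpretation} $I$ of an alphabet $\Sigma$ assigns a relation $I(a)$ on $\N^d$ to each letter. For a word, $I(a_1\cdots a_k)$ is the composition of $I(a_1),\dots,I(a_k)$ in this order, and $I(\varepsilon)$ is the identity. For a language, $I(W)=\bigcup_{w\in W}I(w)$. Inclusions and properties of interpretations are meant letter by letter.

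A \emph{grammar} over $\Sigma$ consists of a finite set $\cX$ of nonterminals and, for each $X\in\cX$, a possibly infinite language $W_X\subseteq(\Sigma\cup\cX)^*$. An occurrence of $X$ can be rewritten to any word of $W_X$. We write $\Gen(X)\subseteq\Sigma^*$ for the language generated from $X$.

Given weights $\omega\colon\Sigma\to\Z$, let $Z_\omega$ be the set of words of total weight $0$. Let $B_\omega\subseteq Z_\omega$ consist of those words all of whose prefixes have non-negative weight. Define $\cK$ as the least class that contains the finite languages and is closed under two operations:
\begin{description}
\item[Adding a counter] If $W\in\cK$, then $W\cap B_\omega$ and $W\cap Z_\omega$ are in $\cK$.
\item[Recursion] If all languages $W_X$ of a grammar are in $\cK$, then so is each $\Gen(X)$.
\end{description}
Algorithms receive a language of $\cK$ as an expression that builds it.

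\subparagraph*{Main results.}

\begin{theorem}\label{thm:main}
The reachability problem for $\Gamma$ is decidable if and only if $\Gamma^-$ has no induced $C_4$ and no induced $P_4$. A single algorithm works for all such $\Gamma$.
\end{theorem}

The ``only if'' direction is proved in~\cite{Zetzsche}. The ``if'' direction follows from the next theorem, which in turn rests on the existence of invariants.

\begin{theorem}\label{thm:control}
Given $W\in\cK$, a monotone semilinear interpretation $I$ and a semilinear set $Y$, it is decidable whether $I(W)\subseteq Y$.
\end{theorem}

\begin{theorem}\label{thm:invariant}
Consider a grammar with all $W_X$ in $\cK$, a monotone semilinear interpretation $I$ of its terminals, a nonterminal $X_0$, and a semilinear set $Y\supseteq I(\Gen(X_0))$. Then $I$ extends to a monotone semilinear interpretation $J$ of terminals and nonterminals such that $J(X_0)\subseteq Y$ and $J(W_X)\subseteq J(X)$ for all $X$.
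\end{theorem}

\begin{corollary}\label{cor:monus}
Given $W\in\cK$, a VASS whose transitions are labeled by letters, and two configurations, it is decidable whether some run between them is labeled by a word of $W$. This holds in classical and in monus semantics.
\end{corollary}

\begin{table}[t]
\centering
\begin{tabular}{lll}\toprule
Induced $C_4$ or $P_4$ in $\Gamma^-$ & Storage & Reachability\\\midrule
no & VASS & decidable~\cite{Mayr}\\
no & graph groups & decidable~\cite{LohreySteinberg}\\
no & does not realize pushdown VASS & decidable~\cite{Zetzsche}\\
no & pushdown VASS & decidable~\cite{GKM}\\
no & arbitrary & \textbf{decidable (this work)}\\
yes & arbitrary & undecidable~\cite{Zetzsche}\\\bottomrule
\end{tabular}
\caption{Reachability for graph monoids.}\label{table-results}
\end{table}

\section{Tame sets}\label{sec:tame}

A \emph{cell} $A$ in $\Z^n$ consists of a coset $b+\Lambda$ of a subgroup $\Lambda\subseteq\Z^n$ and finitely many integer linear forms $f_1,\dots,f_m$, where $m\ge0$. We require that some $q\in\Lambda$ satisfies $f_i(q)>0$ for all $i$. Such vectors $q$ are the \emph{interior directions} of $A$. For $z\in b+\Lambda$ we define the semilinear set
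\[
A[z]=\{x\in b+\Lambda\mid f_i(x)\ge f_i(z)\text{ for all }i\}.
\]
A sequence $(x_n)$ \emph{goes deep into} $A$ if each $A[z]$ contains all but finitely many of its members. Equivalently, it eventually lies in $b+\Lambda$ and all $f_i(x_n)$ tend to infinity. In that case $x_{n'}-x_n$ is an interior direction whenever $n$ is large and $n'$ is much larger.

A set $E$ is \emph{dense in} $A$ if, for all $x\in b+\Lambda$ and all interior directions $q$, we have $x+Nq\in E$ for all large $N\in\N$. To prove density, we may replace each $q$ by a positive multiple $kq$, because the points $x,x+q,\dots,x+(k-1)q$ can be treated separately.

\begin{definition}
A sequence is \emph{$E$-good} if it goes deep into a cell in which $E$ is dense. A set $E_0$ is \emph{tame in} $E$ if $E_0\subseteq E$ and every infinite sequence in $E_0$ has an $E$-good subsequence. A set is \emph{tame} if it is tame in itself.
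\end{definition}

Constant sequences in $E$ are $E$-good. Tameness of $E_0$ in $E$ persists if $E_0$ shrinks or $E$ grows.

\begin{lemma}\label{lem:closure}
Let $\varphi$ be an integer affine map.
\begin{enumerate}
\item If $(x_n)$ is $E$-good, then $(\varphi(x_n))$ is $\varphi(E)$-good.
\item Pairs ``$E_0$ tame in $E$'' are closed under finite unions, intersections, products and images under $\varphi$, each applied to both sets. Hence they are closed under composition of relations.
\item Semilinear sets are tame.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $A$ be the witnessing cell, let $\varphi_0$ be the linear part of $\varphi$, and let $P$ be the cone of all $q\in\R\Lambda$ with $f_i(q)\ge0$ for all $i$. The cone $\varphi_0(P)$ is rational polyhedral and spans $\R\varphi_0(\Lambda)$. Take the cell with coset $\varphi(b+\Lambda)$ whose forms $g_j$ define the facets of this cone. By Farkas' lemma, $g_j\circ\varphi_0$ agrees on $\Lambda$ with a non-zero non-negative combination of the $f_i$. So $(\varphi(x_n))$ goes deep into the new cell. Linear maps send the relative interior of a convex set onto the relative interior of its image. So every interior direction of the new cell has a positive multiple that is the image of an interior direction of $A$. Density of $\varphi(E)$ follows.

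(2) For unions use the pigeonhole principle, and for images use~(1). For intersections and products, pass to a subsequence twice. Then intersect or multiply the two cosets and keep all forms.

(3) By (2) it suffices to treat $\N$, where every sequence has a subsequence that is constant or tends to infinity.
\end{proof}

\begin{lemma}\label{lem:cover}
If $E_0$ is tame in $E$, then $E_0$ is covered by finitely many sets $A[z]$ such that $E$ is dense in $A$ and $z\in E$.
\end{lemma}
\begin{proof}
There are countably many such sets. If no finite number of them suffices, choose $x_n\in E_0$ outside the first $n$. A subsequence goes deep into a cell $A$ in which $E$ is dense. By density, the coset of $A$ contains some $z\in E$. Then $A[z]$ contains infinitely many $x_n$, a contradiction.
\end{proof}

\subparagraph*{Sums.} The next lemma describes which vectors are sums of elements of a tame set.

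\begin{lemma}\label{lem:sums}
Let $F_0$ be tame in $F$, and let $G$ be the group generated by $F_0$. There is a cell with coset $G$ whose forms are non-negative on $F_0$ and in which the set of finite sums of elements of $F\cap G$ is dense.
\end{lemma}
\begin{proof}
Since $G$ is semilinear, $F_0$ is tame in $F\cap G$. Cover $F_0$ by sets $A_j[z_j]$ as in \cref{lem:cover}, with $E=F\cap G$. Let $P_j$ be the cone of $A_j$, as in the proof of \cref{lem:closure}. Then $A_j[z_j]\subseteq z_j+P_j$. By density, $P_j$ lies in the closure of the convex cone generated by $F\cap G$. So does the rational polyhedral cone $P$ generated by all $z_j$ and $P_j$. This cone contains $F_0$ and spans $\R G$. Let the forms of the cell define its facets.

An interior direction $q$ lies in the relative interior of the cone generated by $F\cap G$. So $q=\sum_i\lambda_im_i$ with all $\lambda_i>0$, for finitely many $m_i\in F\cap G$ that we can choose to generate $G$. For $x\in G$, the vector $x+Nq-\sum_i\lfloor N\lambda_i\rfloor m_i$ is bounded and lies in $G$. It is therefore a combination of the $m_i$ with bounded integer coefficients. For large $N$, this expresses $x+Nq$ with coefficients in $\N$.
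\end{proof}

By applying density to $x-m$ instead of $x$, we can also require the sum for $x+Nq$ to include any fixed finite multiset of elements of $F\cap G$, with total $m$.

\subparagraph*{Dimension.}
The \emph{dimension} of a set is the least $k$ such that finitely many affine subspaces of dimension $k$ cover it, and $\dim\emptyset=-1$. A \emph{linearization} of a tame set $E$ is the union $\overline E$ of a cover as in \cref{lem:cover}, with $E_0=E$. It is a semilinear superset of $E$.

\begin{lemma}\label{lem:dim}
Let $E,E'$ be disjoint tame sets of dimension at most $k$, where $k\ge0$. Then all linearizations satisfy $\dim(\overline E\cap\overline{E'})<k$.
\end{lemma}
\begin{proof}
If $E$ is dense in a cell with group $\Lambda$, then $\Lambda$ has rank at most $k$. Otherwise some interior direction is parallel to none of the subspaces covering $E$, which contradicts density. The same holds for $E'$.

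Suppose that two sets $A[z]$ and $A'[z']$ from the two covers intersect in dimension at least $k$. Then the intersection contains a linear set $b+\N p_1+\dots+\N p_r$ of dimension $k$. The periods $p_j$ lie in both groups and span the same space as each. All forms of $A$ and $A'$ are non-negative on the periods, and no form vanishes on all of them. So $q=\sum_jp_j$ is an interior direction of both cells, and $b+Nq\in E\cap E'$ for large $N$.
\end{proof}

\section{Iterating one relation}\label{sec:star}

An \emph{$R$-chain} is a finite sequence of configurations in which consecutive ones are related by $R$. We write $R^*$ for the reflexive transitive closure. We use the following consequence of Dickson's lemma.
\begin{quote}
$(*)$ For every downward closed $D\subseteq\N^K$ there is an $h_0$ such that $x\in D$ and $x[i]>h_0$ imply $x+h\ee_i\in D$ for all $h\in\N$.
\end{quote}
Indeed, take $h_0$ above all entries of the finitely many minimal elements outside $D$. The next lemma is a form of Karp--Miller acceleration~\cite{KM}.

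\begin{lemma}\label{lem:pump}
Let $R$ be a monotone relation on $T\times\N^K$ with $T$ finite, and let $\Omega$ be a set of configurations. Suppose that for every $h$ there is an $R$-chain from $\Omega$ in which each coordinate exceeds $h$ somewhere. Then for every $h$ there is an $R$-chain from $\Omega$ to a configuration in which all coordinates exceed $h$.
\end{lemma}
\begin{proof}
For $J\subseteq K$, let $D_J$ be the set of configurations $x$ with the following property: for every $h$, some $y\ge x$ with the same state is reachable from $\Omega$ and exceeds $h$ on all of $J$. Each $D_J$ is downward closed, and it is closed under $R$-steps by monotonicity. Also $\Omega\subseteq D_\emptyset$. Choose $h_0$ by $(*)$ for all $J$ and all states. Then $x\in D_J$ and $x[i]>h_0$ imply $x\in D_{J\cup\{i\}}$. So the chain given for $h_0$ ends in $D_K$.
\end{proof}

\begin{proposition}\label{prop:star-tame}
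Let $R$ be a monotone relation on $Q\times\N^d$. If $R_0$ is tame in $R$, then $R_0^*$ is tame in $R^*$.
\end{proposition}
\begin{proof}
Suppose not. Then there are $R_0$-chains $\pi_n$ from $s_n$ to $t_n$ such that $(s_n,t_n)$ has no $R^*$-good subsequence. Let $K$ be a set of counters such that all other counters are bounded throughout these chains. The \emph{type} of a configuration is its state together with its values outside $K$. Let $T$ be the finite set of types in the chains.

A step $(x,y)$ from type $\tau$ to type $\tau'$ has the \emph{vector} $(\ee_{(\tau,\tau')},(y-x)|_K)$. Let $F_0$ be the set of vectors of steps in the chains, and $G$ the group it generates. Choose the chains and $K$ so that $(|K|,\operatorname{rank}G)$ is lexicographically minimal. After passing to a subsequence, the types $\tau_s,\tau_t$ of $s_n,t_n$ are constant, and each of their coordinates is constant or tends to infinity. Let $U,V\subseteq K$ be the coordinates that tend to infinity in $s_n$ and in $t_n$, respectively. The set $F_0$ is non-empty, since the identity relation is tame.

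\emph{All directions are used.}
Let $\sigma_n$ be the sum of the vectors along $\pi_n$. We claim that $f(\sigma_n)\to\infty$ for every integer linear form $f$ that is non-negative on $F_0$ and non-zero on $G$. Otherwise, infinitely many $\pi_n$ have at most $c$ steps with $f>0$, for some $c$. The segments between these steps generate a group of smaller rank. By minimality, their pairs of endpoints form a set that is tame in $R^*$. Composing at most $2c+1$ relations by \cref{lem:closure} gives a contradiction.

Consider the graph on $T$ whose edges are the pairs $(\tau,\tau')$ occurring in $F_0$. By the claim, $\pi_n$ uses each edge at least twice for large $n$. So the graph is strongly connected. Let $F$ be the set of vectors of all $R$-steps between types in $T$. By \cref{lem:closure}, $F_0$ is tame in $F$. Let $f_1,\dots,f_r$ be the forms given by \cref{lem:sums}. By the claim, all $f_j(\sigma_n)$ tend to infinity.

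\emph{Pumps.}
By minimality of $K$, the maximum of each counter of $K$ on $\pi_n$ tends to infinity. Apply \cref{lem:pump} to the steps of the chains, shifted by vectors in $\N^K$, and then return to $\tau_s$ along a fixed path of the graph. This gives an $R$-chain $\alpha$ from some $s_n$ to $s_n+p$, where $p\in\Z^K$ is positive on $K\setminus U$. The reversed argument gives an $R$-chain $\beta$ from $t_{n'}+p'$ to some $t_{n'}$, where $p'\in\Z^K$ is positive on $K\setminus V$. The sums $\sigma_\alpha,\sigma_\beta$ of their vectors lie in $G$.

\emph{Density.}
Consider the coset of all integer triples $(x,y,m)$ such that:
\begin{itemize}
\item $x$ agrees with the $s_n$ outside $U$, and $y$ agrees with the $t_n$ outside $V$;
\item $m\in G$, and the edge counts in $m$ satisfy the flow equations of a path from $\tau_s$ to $\tau_t$;
\item the second component of $m$ is $(y-x)|_K$.
\end{itemize}
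With the forms $x[i]$ for $i\in U$, $y[i]$ for $i\in V$, and $f_j(m)$, this is a cell, and $(s_n,t_n,\sigma_n)$ goes deep into it. We show that the set of triples with $(x,y)\in R^*$ is dense in it. By \cref{lem:closure}(1), this is the desired contradiction.

Let $(a,b,q)$ be an interior direction. After replacing it by a multiple, $a+p$ and $b+p'$ are positive on $K$. By \cref{lem:sums}, we can also assume that $q-\sigma_\alpha-\sigma_\beta$ is a sum of vectors of $R$-steps that use exactly the edges of the graph. By Euler's theorem, these steps can be ordered into a cycle $\gamma$ at $\tau_t$. Its effect is $(b+p')-(a+p)$. Now let $(x,y,m)$ be in the coset. After adding a multiple of the direction, $m$ is likewise the sum of a path $\eta$ of $R$-steps from $\tau_s$ to $\tau_t$.

By monotonicity, $\eta$ and $\gamma$ can be executed from any configuration of the right type whose counters in $K$ are large enough. For large $N$ we therefore have
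\[
x+Na\xrightarrow{\alpha^N}x+N(a+p)\xrightarrow{\eta}y+N(a+p)\xrightarrow{\gamma^N}y+N(b+p')\xrightarrow{\beta^N}y+Nb,
\]
as we now check. Each iteration of $\alpha$ starts above $s_n$. Outside $U$ this holds because $p$ is non-negative there. On $U$ it holds because the values lie between those of $x+Na$ and $x+N(a+p)$, which both grow with $N$. The argument for $\beta$ is symmetric. During $\eta\gamma^N$, all counters in $K$ are at least $N$ minus a constant.
\end{proof}

\begin{proposition}\label{prop:star-stable}
Let $R$ be a tame monotone relation on $Q\times\N^d$, and let $Y\supseteq R^*$ be semilinear. Then there is a semilinear $R'\supseteq R$ with $(R')^*\subseteq Y$.
\end{proposition}
\begin{proof}
Let $\Omega$ be the set of pairs of configurations. Write $(s,x)\preceq(s,y)$ if $(x,y)\in R^*$. This preorder on $\Omega$ is tame by \cref{prop:star-tame}. Call disjoint semilinear sets $S,S'\subseteq\Omega$ \emph{separated} if no element of $S$ is below an element of $S'$. The identity relation and $\Omega\setminus Y$ are separated.

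Let $S,S'$ be separated, and suppose that $D=\Omega\setminus(S\cup S')$ is non-empty. The set $E$ of elements of $D$ above some element of $S$ is tame. Put $S_1'=S'\cup(D\setminus\overline E)$. The set $E'$ of elements of $D$ below some element of $S_1'$ is tame and disjoint from $E$. Put $S_1=S\cup(D\setminus\overline{E'})$. Then $S_1,S_1'$ are separated. The remaining set $D\cap\overline E\cap\overline{E'}$ has smaller dimension than $D$ by \cref{lem:dim}.

After finitely many rounds, we have a semilinear $S\subseteq Y$ that contains the identity and is upward closed for $\preceq$. Let $R'$ consist of all $(x,y)$ such that $(s,x)\in S$ implies $(s,y)\in S$ for every $s$. Then $R'$ is semilinear, $R\subseteq R'$, and $(R')^*\subseteq S$.
\end{proof}

\subparagraph*{Tame and stable languages.}
We can now state the two properties that we carry through the definition of $\cK$. Both quantify over all dimensions $d$.

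\begin{definition}
A language $W$ is \emph{tame} if $I_0(W)$ is tame in $I(W)$ whenever $I$ is a monotone interpretation and $I_0$ is tame in $I$. It is \emph{stable} if, for every tame monotone $I$ and every semilinear $Y\supseteq I(W)$, there is a semilinear $I'\supseteq I$ with $I'(W)\subseteq Y$.
\end{definition}

We can always take $I'$ monotone, since the largest monotone subset of a semilinear relation is semilinear. Both properties are preserved by finite unions.

\begin{lemma}\label{lem:base}
Finite languages are tame and stable. If $W$ is tame and stable, then so are $W\cap B_\omega$ and $W\cap Z_\omega$.
\end{lemma}
\begin{proof}
Take a finite automaton with state set $Q$ for the finite language. Let $R$ relate $(p,u)$ to $(q,v)$ if $(u,v)\in I(a)$ for some transition $(p,a,q)$, and define $R_0$ from $I_0$ in the same way. Tameness follows from \cref{prop:star-tame}. For stability, apply \cref{prop:star-stable} to the following set: all pairs $((p,u),(q,v))$ such that $(u,v)\in Y$ if $p$ is initial and $q$ is final. Let $I'(a)$ consist of those $(u,v)$ with $((p,u),(q,v))\in R'$ for all transitions $(p,a,q)$.

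For the second statement, let $I^+(a)$ act as $I(a)$ and also add $\omega(a)$ to a new counter. Then $I(W\cap B_\omega)$ is obtained from $I^+(W)$ by requiring the new counter to start and end at $0$, and projecting it away. For $I(W\cap Z_\omega)$ we require it to start and end at the same value. So tameness follows from \cref{lem:closure}. Moreover, each of the inclusions $I(W\cap B_\omega)\subseteq Y$ and $I(W\cap Z_\omega)\subseteq Y$ is equivalent to $I^+(W)\subseteq Y^+$, for a semilinear $Y^+$ computable from $Y$. If stability of $W$ yields $J\supseteq I^+$, let $I'$ be the largest interpretation with $(I')^+\subseteq J$. It is semilinear and contains $I$.
\end{proof}

\section{Recursion preserves tameness}\label{sec:rec-tame}

Fix a grammar in which all $W_X$ are tame, a monotone interpretation $I$ of its terminals in dimension $d$, and an interpretation $I_0$ that is tame in $I$.

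\subparagraph*{Labels and frames.}
A \emph{label} is a triple $(X,u,v)\in\cX\times\N^{2d}$, with \emph{input} $u$ and \emph{output} $v$. Let
\[
L=\{(X,u,v)\mid (u,v)\in I(\Gen(X))\}.
\]
This set is closed under adding vectors $(w,w)$ with $w\in\N^d$.

Let $J$ be an interpretation of the terminals and $Z$ a set of labels. A \emph{$(J,Z)$-frame} with \emph{head} $(X,u,v)$ consists of a word $a_1\cdots a_k\in W_X$ and vectors $u=x_0,x_1,\dots,x_k=v$ in $\N^d$. Each step $(x_{j-1},x_j)$ is declared to be of one of three kinds:
\begin{itemize}
\item a \emph{terminal step}, where $a_j$ is a terminal and $(x_{j-1},x_j)\in J(a_j)$;
\item a \emph{closed step}, where $(a_j,x_{j-1},x_j)\in Z$;
\item a \emph{call} of a label $(a_j,u',v')$, where $(x_{j-1},x_j)=(u'+w,v'+w)$ for some $w\in\N^d$.
\end{itemize}
The call is \emph{exact} if $w=0$. An $(I,L)$-frame is called \emph{real}. If all labels called by a real frame are in $L$, then so is its head.

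Let $M(J,Z)$ be the set of pairs (head, called label) of the $(J,Z)$-frames with exactly one call, and put $M=M(I,L)$. This is a monotone relation on $\cX\times\N^{2d}$: to add $(w,w')$ to both labels, shift the part before the call by $w$ and the part after it by $w'$. If $(\ell,\ell')\in M^*$ and $\ell'\in L$, then $\ell\in L$.

Let $g$ be a partial map from labels to $\N^m$ with a semilinear graph. Consider the $(J,Z)$-frames that call only labels in the domain of $g$. Let $\Rec_g(J,Z)$ be the set of pairs (head, sum of $g$ over all calls) of these frames.

\begin{lemma}\label{lem:record}
\begin{enumerate}
\item If $Z$ is tame in $L$, then $\Rec_g(I_0,Z)$ is tame in $\Rec_g(I,L)$. In particular, $M(I_0,Z)$ is tame in $M$.
\item Suppose that all $W_X$ are stable and that $I$ and $L$ are tame. For every semilinear $S\supseteq\Rec_g(I,L)$ there are semilinear $I'\supseteq I$ and $Z'\supseteq L$ with $\Rec_g(I',Z')\subseteq S$. The same holds with $M(\cdot,\cdot)$ in place of $\Rec_g(\cdot,\cdot)$.
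\end{enumerate}
\end{lemma}
\begin{proof}
Add $m$ counters, and define an interpretation $[J,Z]$ of terminals and nonterminals as follows. Terminal steps and closed steps leave the new counters unchanged. A call of $\ell$ adds $g(\ell)$ to them. The calls form a monotone semilinear relation, so $[I,L]$ is monotone, and $[I_0,Z]$ is tame in it. The set $\Rec_g(J,Z)$ is obtained from the relations $[J,Z](W_X)$ by requiring the new counters to start at zero. This proves~(1).

For (2), stability gives a semilinear interpretation containing $[I,L]$ under which all the resulting pairs lie in $S$. Take the largest $I'$ and $Z'$ for which $[I',Z']$ is contained in it. They are semilinear.

The statements on $M$ follow by taking $g(\ell)=(1,\ell)$ and requiring the first component of the sum to be $1$.
\end{proof}

\subparagraph*{Trees.}
In the rest of this section, a set of labels is called \emph{safe} if it is tame in $L$. For a safe $Z$, a \emph{$Z$-tree} is a finite ordered tree in which each node carries an $(I_0,Z)$-frame with exact calls. The label of a node is the head of its frame, and the labels of its children are the called labels, in order. All labels in a $Z$-tree lie in $L$. If $Z'$ is safe too, we can \emph{cut} a subtree whose root label is in $Z'$ by turning its call into a closed step. This yields a $(Z\cup Z')$-tree.

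\begin{lemma}\label{lem:leaves}
For safe $Z$ and $c\in\N$, the root labels of the $Z$-trees with at most $c$ leaves form a safe set.
\end{lemma}
\begin{proof}
We use induction on $c$, the case $c=0$ being empty. Descend from the root to the first node $\nu$ that does not have exactly one child. The subtrees of its children have fewer than $c$ leaves, so they can be cut. By \cref{lem:record}(1) with $g$ nowhere defined, the possible labels of $\nu$ form a safe set. The root is related to $\nu$ by $M(I_0,Z)^*$, which is tame in $M^*$ by \cref{prop:star-tame}. Now apply \cref{lem:closure}.
\end{proof}

\begin{proposition}\label{prop:rec-tame}
If all $W_X$ are tame, then all $\Gen(X)$ are tame.
\end{proposition}

It suffices to show that the root labels of $\emptyset$-trees form a safe set. The proof takes the rest of this section.

\subparagraph*{A minimal counterexample.}
Suppose that there are a safe $Z$ and $Z$-trees $\theta_n$ whose root labels have no $L$-good subsequence. Let $K$ be a set of coordinates of $\N^{2d}$ outside which all labels in these trees are bounded. It consists of the inputs of a set $\Kin$ of counters and the outputs of a set $\Kout$ of counters. Put $C=\Kin\cup\Kout$.

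The \emph{type} of a label is its nonterminal together with its values outside $K$. Let $T$ be the finite set of types in the trees. The \emph{effect} of a label is $\Delta(X,u,v)=(v-u)|_C$. Consider a frame with head $\ell$ of type $\tau$ that calls labels $\ell_1,\dots,\ell_k$ of types $\tau_1,\dots,\tau_k$, all in $T$. Its \emph{vector} is
\[
\Bigl(\ee_\tau,\ \sum_j\ee_{\tau_j},\ \Delta(\ell)-\sum_j\Delta(\ell_j)\Bigr)\in\Z^T\times\Z^T\times\Z^C.
\]
For $m=(m_1,m_2,m_3)$ in this space, put $\bal(m)=m_1-m_2$ and $\Delta(m)=m_3$. For a node $\nu$, let $\sigma(\nu)$ be the sum of the vectors in its subtree. Then $\bal(\sigma(\nu))$ is the unit vector of the type of $\nu$, and $\Delta(\sigma(\nu))$ is the effect of its label. Write $\sigma_n$ for this sum at the root of $\theta_n$.

Let $F_0$ be the set of vectors of frames in the trees, and $G$ the group it generates. Choose $Z$, the trees and $K$ so that
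\[
(|K|,\ |T|,\ \operatorname{rank}G)
\]
is lexicographically minimal. Then any family of trees over a common safe set that has a smaller triple has a safe set of root labels. After passing to a subsequence, the roots $(X_0,u_n,v_n)$ have a constant type $\tau_0$, and each coordinate is constant or tends to infinity. Let $U\subseteq\Kin$ and $V\subseteq\Kout$ be the counters that tend to infinity in $u_n$ and in $v_n$, respectively. We have $K\neq\emptyset$, since otherwise the root labels would be constant.

A \emph{move} is the pair of labels of a node and one of its children in some $\theta_n$. Moves belong to $M$. The \emph{type graph} on $T$ has an edge for each move.

\begin{lemma}\label{lem:minimal}
\begin{enumerate}
\item The type graph is strongly connected.
\item For every $h$, some $\theta_n$ has a branch on which each coordinate in $K$ exceeds $h$ somewhere.
\item For every $h$ and $i\in\Kin$, some node with input above $h$ in counter $i$ lies in the subtree of a node that has a sibling to its left. The same holds for $\Kout$, outputs, and siblings to the right.
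\item If an integer linear form $f$ is non-negative on $F_0$ and non-zero on $G$, then $f(\sigma_n)\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Every type is reachable from $\tau_0$. Suppose that some types cannot reach $\tau_0$. The subtrees with such root types do not contain $\tau_0$, so their root labels form a safe set. Cutting them gives a counterexample with fewer types.

(2) Suppose this fails for $h$. For a node $\nu$, let $K(\nu)\subsetneq K$ be the set of coordinates in $K$ that exceed $h$ at $\nu$ or at an ancestor. We show by downward induction on $j$ that the labels of nodes with $|K(\nu)|\ge j$ form a safe set. For $j=|K|$ the set is empty. If $|K(\nu)|=j$, take the subtree of $\nu$ and cut all nodes $\mu$ with $|K(\mu)|>j$. The remaining labels are uniformly bounded outside $K(\nu)$, so minimality of $|K|$ applies. The case $j=0$ is a contradiction.

(3) Otherwise, input $i$ is bounded in all subtrees rooted at nodes that have a left sibling. By minimality of $|K|$, these subtrees can be cut. Only the leftmost branch remains, which contradicts \cref{lem:leaves}. The case of outputs is symmetric.

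(4) Otherwise, infinitely many $\theta_n$ have at most $c$ nodes whose vector has $f>0$, for some $c$. The subtrees without such nodes generate a group of smaller rank, so their root labels form a safe set. In particular, only finitely many of these $\theta_n$ have no such node. Cutting the subtrees leaves trees with at most $c$ leaves, which contradicts \cref{lem:leaves}.
\end{proof}

\subparagraph*{Realizing effects.}
Let $F$ be the set of vectors of real frames. By \cref{lem:record}(1) with $g(X,u,v)=(\ee_\tau,u|_C,v|_C)$ on labels of type $\tau\in T$, the set $F_0$ is tame in $F$. Let $A_G$ be the cell given by \cref{lem:sums}. By \cref{lem:minimal}(4), the sequence $(\sigma_n)$ goes deep into $A_G$.

A label \emph{matches} a type $\tau$ if it has the nonterminal of $\tau$ and agrees with $\tau$ on the inputs and outputs of all counters outside $C$. Let $E_\tau$ be the set of effects of labels in $L$ that match $\tau$. By monotonicity, if $e\in E_\tau$, then $L$ contains \emph{every} label that matches $\tau$, has effect $e$, and is large enough on $C$.

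\begin{lemma}\label{lem:effects}
Let $m\in G$ with $\bal(m)=\ee_\tau$, and let $q$ be an interior direction of $A_G$ with $\bal(q)=0$. Then $\Delta(m+Nq)\in E_\tau$ for all large $N$.
\end{lemma}
\begin{proof}
For large $N$, the vector $m+Nq$ is the sum of the vectors of a multiset of real frames. We can require this multiset to include, for each edge of the type graph, a frame that witnesses it. View each frame as a context-free production on types. We use a standard fact~\cite{Esparza}: a finite multiset of productions forms a derivation tree with root $\tau$ if two conditions hold. First, the numbers of left-hand occurrences minus the numbers of right-hand occurrences form the vector $\ee_\tau$. Second, all symbols that occur are reachable from $\tau$ by these productions. Both conditions hold here.

By induction on this tree, it remains to check the following. Suppose a real frame with vector $m'$ and head of type $\tau'$ calls $\ell_1,\dots,\ell_k$, of types $\tau_1,\dots,\tau_k$, and let $e_j\in E_{\tau_j}$. Then $\Delta(m')+\sum_je_j\in E_{\tau'}$. To see this, shift the part of the frame between calls $j$ and $j+1$ by $w_j\in\N^C$, for $0\le j\le k$. Here $w_j-w_{j-1}=e_j-\Delta(\ell_j)$ and $w_0$ is large. The step of call $j$ now has effect $e_j$ and is large on $C$, so it belongs to $L$. Hence the new head is in $L$, and it has the stated effect.
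\end{proof}

\subparagraph*{The pump.}
Let $H=\{\Delta(m)\mid m\in G,\ \bal(m)=0\}$. The \emph{displacement} of a pair of labels $((X,u,v),(X',u',v'))$ is $(u'-u,v'-v)$. If a sequence of moves forms a closed walk in the type graph, then its total displacement $(p,p')$ vanishes outside $K$ and satisfies $p-p'\in H$. Indeed, $p-p'=\Delta(m)$, where $m$ is the sum of $\sigma(\text{parent})-\sigma(\text{child})$ over these moves, and $\bal(m)=0$.

Moves alone can only pump the coordinates in $K$. Branching lets us pump both the input and the output of every counter in $C$.

\begin{lemma}\label{lem:wide}
For every $c$, there are a root label $\ell_0=(X_0,u_n,v_n)$ and $p,p'\in\Z^C$ such that $(\ell_0,\ell_0+(p,p'))\in M^*$ and $p-p'\in H$. Moreover, $p$ is at least $c$ on $C\setminus U$, and $p'$ is at least $c$ on $C\setminus V$.
\end{lemma}
\begin{proof}
Choose $h_0$ by $(*)$ for the downward closures of the sets of labels of each type in the trees.

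Let $i\in\Kin\setminus\Kout$. By \cref{lem:minimal}(3), some node with label $\ell$ has children with labels $\ell_1$ and $\ell_2$, the first to the left of the second, such that the subtree of the second contains a node $\nu$ with input above $h_0$ in counter $i$. By $(*)$, some node $\nu'$ of the same type has the label of $\nu$ plus a vector $(z,z')\in\N^K$ with $z[i]\ge c$. We have $z'-z=\Delta(\sigma(\nu')-\sigma(\nu))\in H$. The label $\ell_2$ is related by $M^*$ to that of $\nu$, and the label of $\nu'$ is in $L$. So $\ell_2+(z,z')\in L$ by monotonicity of $M$.

Use this label in place of $\ell_2$ in the frame of $\ell$. Shift the part between the two calls by $z$ and the part after them by $z'$. This shows that
\[
\bigl(\ell+(0,z'),\ \ell_1+(0,z)\bigr)\in M.
\]
Call this pair the \emph{modified move} for $i$. Compared with the move $(\ell,\ell_1)$, it needs larger values only on coordinates in $K$. It changes the output displacement by $z-z'$, which is non-negative outside $\Kout$, zero outside $C$, and at least $c$ on counter $i$. Symmetrically, each $i\in\Kout\setminus\Kin$ has a modified move that raises input $i$ by at least $c$.

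Take a closed walk $\gamma$ of moves at $\tau_0$ that contains all the moves just considered, and replace one occurrence of each by its modified version. Since $M$ is monotone, $\gamma$ can be followed from every label of type $\tau_0$ that is large enough on $K$. It raises the inputs in $C\setminus\Kin$ and the outputs in $C\setminus\Kout$ by at least $c$.

Finally, apply \cref{lem:pump} to the moves shifted by $\N^K$, using \cref{lem:minimal}(2). This leads from some root label $\ell_0$ to a label that is as large as we like on $K$. Return to $\tau_0$ along a fixed walk, and then follow $\gamma$. The root labels are constant outside $U$ and $V$, so the total displacement $(p,p')$ satisfies the bounds if the label was large enough. The underlying moves form a closed walk, and each modification changes $p-p'$ by an element of $H$. So $p-p'\in H$.
\end{proof}

\subparagraph*{Density.}
We now finish the proof of \cref{prop:rec-tame}. Consider the coset of all integer triples $(x,y,m)$ such that $x$ agrees with the $u_n$ outside $U$, $y$ agrees with the $v_n$ outside $V$, and
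\[
m\in G,\qquad \bal(m)=\ee_{\tau_0},\qquad\Delta(m)=(y-x)|_C.
\]
Take as forms $x[i]$ for $i\in U$, $y[i]$ for $i\in V$, and the forms of $A_G$ applied to $m$. The sequence $(u_n,v_n,\sigma_n)$ goes deep into this cell. We show that the set of triples with $(X_0,x,y)\in L$ is dense in it. By \cref{lem:closure}(1), this contradicts the choice of the trees.

Since $K\ne\emptyset$, \cref{lem:minimal}(3) gives a node with at least two children. So there is a closed walk $\gamma$ of moves at $\tau_0$ in which some move leads to a child that has a left sibling $\nu$. Let $\tau_1$ be the type of $\nu$. The displacement of $\gamma$ has the form $(r+\Delta(m_\gamma),r)$ with $m_\gamma\in G$ and $\bal(m_\gamma)=0$. We may replace the step of $\nu$ by a step in $L$ with any effect $e\in E_{\tau_1}$. The walk can then still be followed, within $M^*$, from every label that matches $\tau_0$ and is large enough on $C$. Its displacement becomes
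\begin{equation}\label{eq:comb}
\bigl(r+\Delta(m_\gamma)+e-\Delta(\sigma(\nu)),\ r\bigr).
\end{equation}

Apply \cref{lem:wide} with $c$ larger than the absolute value of every entry of $r$, and with $c\ge 1$. Write $p-p'=\Delta(m_0)$ with $m_0\in G$ and $\bal(m_0)=0$. Let $(a,b,q)$ be an interior direction, so that $\bal(q)=0$ and $\Delta(q)=b-a$. After replacing it by a multiple, the vectors $a+p$, $b+p'$ and $b+p'+r$ are positive on $C$. By \cref{lem:effects}, we can also assume that
\[
e:=\Delta(\sigma(\nu)-m_\gamma-m_0+q)\in E_{\tau_1}.
\]
With this $e$, the displacement \eqref{eq:comb} equals $\bigl((b+p'+r)-(a+p),\ r\bigr)$.

Let $(x,y,m)$ be in the coset. By \cref{lem:effects}, after adding a multiple of the direction we have $\Delta(m)\in E_{\tau_0}$. For large $N$, consider the labels
\begin{align*}
\ell^{(1)}&=(X_0,\ x+Na,\ y+Nb),\\
\ell^{(2)}&=(X_0,\ x+N(a+p),\ y+N(b+p')),\\
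\ell^{(3)}&=(X_0,\ x+N(b+p'+r),\ y+N(b+p'+r)).
\end{align*}
Applying the pump $N$ times shows $(\ell^{(1)},\ell^{(2)})\in M^*$. Each application starts above $\ell_0$, exactly as for $\alpha$ in \cref{prop:star-tame}. Following the modified walk $\gamma$ for $N$ rounds shows $(\ell^{(2)},\ell^{(3)})\in M^*$. Indeed, each round starts on the segment between these two labels, where all values on $C$ are at least $N$ minus a constant. Finally, $\ell^{(3)}$ matches $\tau_0$, has effect $\Delta(m)$, and is large on $C$. So $\ell^{(3)}\in L$, and hence $\ell^{(1)}\in L$. This proves density and \cref{prop:rec-tame}.\qed

\section{Recursion preserves stability}\label{sec:rec-stable}

\begin{proposition}\label{prop:rec-stable}
If all $W_X$ are tame and stable, then all $\Gen(X)$ are stable.
\end{proposition}

Let $I$ be tame and monotone, and define $L$ and $M$ as in \cref{sec:rec-tame}, with $I_0=I$. Then $L$ is tame by \cref{prop:rec-tame}, and $M$ is tame by \cref{lem:record}(1). Let $Y_0\supseteq L$ be a semilinear set of labels. It suffices to find a semilinear $I'\supseteq I$ such that all labels derivable with $I'$ lie in $Y_0$.

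\subparagraph*{Approximations.}
There are only countably many semilinear sets. So we can choose semilinear sets $Y_0\supseteq Y_1\supseteq\cdots\supseteq L$ such that every semilinear superset of $L$ contains some $Y_n$. Choose semilinear interpretations $I_1\supseteq I_2\supseteq\cdots\supseteq I$ in the same way, and put $M_n=M(I_n,Y_n)$. These approximations have two properties.
\begin{description}
\item[(A1)] For every $k$ there is a $k'$ such that every $(I_{k'},Y_{k'})$-frame without calls has its head in $Y_k$.
\item[(A2)] Every semilinear set that is disjoint from $M^*$ is disjoint from $M_n^*$ for all large $n$.
\end{description}
Property (A1) is \cref{lem:record}(2) with $g$ nowhere defined. For (A2), \cref{prop:star-stable} gives a semilinear $M'\supseteq M$ such that $(M')^*$ avoids the given set. By \cref{lem:record}(2), $M_n\subseteq M'$ for all large $n$.

Suppose that no $I_n$ works. Then for each $n\ge1$ there is a tree $\theta_n$ of $(I_n,\emptyset)$-frames with exact calls whose root label is outside $Y_0$.

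\subparagraph*{An infinite branch.}
Fix a non-principal ultrafilter $\cU$ on $\N$. From now on, ``almost all'' refers to $\cU$. A \emph{limit node} $\nu$ is a choice of a node $\nu_n$ of $\theta_n$ for almost all $n$. We write $\nu\in S$ if the label of $\nu_n$ is in $S$ for almost all $n$, and similarly for pairs of limit nodes. Call $\nu$ \emph{spurious} if $\nu\notin Y_k$ for some $k$. The roots form a spurious limit node $\nu^0$.

\begin{lemma}\label{lem:branch}
There are spurious limit nodes $\nu^1,\nu^2,\dots$ such that $\nu^j\in Y_j$ and $(\nu^j,\nu^{j'})\in M_j^*$ for all $1\le j<j'$.
\end{lemma}
\begin{proof}
Given a spurious $\nu^{j}$, choose $k>j$ with $\nu^j\notin Y_k$, and take $k'$ from (A1). In the subtree of $\nu^j_n$, take a lowest node whose label is outside $Y_k$. For $n\ge k'$, this node has a child whose label is outside $Y_{k'}$, by (A1). Let $\nu^{j+1}_n$ be that child. Then $\nu^{j+1}$ is spurious. For almost all $n$, all labels in the subtree of $\nu^{j+1}_n$ lie in $Y_k\subseteq Y_{j+1}$. For such $n\ge j+1$, every pair of a parent and a child in this subtree is therefore in $M_{j+1}$.
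\end{proof}

Let $\cT$ be the family of semilinear sets $S$ such that $\nu^j\in S$ for almost all $j$. It is closed under intersection, and it contains each semilinear set or its complement. It contains all $Y_k$, so each of its members meets $L$. Choose a sequence in $L$ whose $k$-th member lies in the first $k$ sets of $\cT$, in some enumeration. As $L$ is tame, a subsequence goes deep into a cell $A$ in which $L$ is dense. The complement of a set $A[z]$ cannot be in $\cT$, so all sets $A[z]$ are in $\cT$.

Let $\Phi$ consist of the forms of $A$ and all coordinate functions of labels, including the nonterminal. For $\phi\in\Phi$, let $\phi(\nu^j)$ be the limit along $\cU$ of $\phi$ on the labels of $\nu^j_n$. Pass to a subsequence of the $\nu^j$ and renumber it, which preserves \cref{lem:branch}. We can arrange that all $\nu^j$ lie in the coset of $A$, that $f(\nu^j)\ge j$ for each form $f$ of $A$, and that $\Phi$ splits into three parts:
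\begin{itemize}
\item $\Phi_\infty$, where $\phi(\nu^j)=\infty$ for all $j$;
\item $\Phi_\uparrow$, where $\phi(\nu^j)$ is finite and strictly increasing in $j$;
\item $\Phi_=$, where $\phi(\nu^j)$ is finite and independent of $j$.
\end{itemize}
No form of $A$ is in $\Phi_=$.

\subparagraph*{A real context.}
Let $S$ be the set of pairs $(\ell,\ell')$ of labels in the coset of $A$ with two properties. On both labels, each $\phi\in\Phi_=$ takes its constant value. For each $\phi\in\Phi_\uparrow$, we have $\phi(\ell')>\phi(\ell)$. This set is semilinear, and $(\nu^j,\nu^{j+1})\in S\cap M_j^*$ for every $j$. By (A2), there is a pair $(\ell,\ell')\in S\cap M^*$. Put $\delta=\ell'-\ell$.

Fix $j$ so large that $\phi(\nu^j)\ge\phi(\ell)$ for all $\phi\in\Phi_\uparrow$. As $\nu^j$ is spurious, we have $\nu^j\notin Y_k$ for some $k$. So among the labels of the nodes $\nu^j_n$ there is a sequence outside $Y_k$ and inside the coset of $A$ on which each $\phi\in\Phi_=\cup\Phi_\uparrow$ equals $\phi(\nu^j)$, and each $\phi\in\Phi_\infty$ tends to infinity.

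The complement of $Y_k$ is semilinear, hence tame. So a subsequence goes deep into a cell in which this complement is dense. Let $x$ be a late member of the subsequence, and let $x+q$ be a much later one. Then
\[
x+Nq\notin Y_k\quad\text{for all large }N.
\]
Moreover, $q$ lies in the group of $A$, vanishes under $\Phi_=\cup\Phi_\uparrow$, and is positive under $\Phi_\infty$. After replacing $q$ by a multiple, $q+\delta$ is positive under $\Phi_\infty\cup\Phi_\uparrow$. It is thus an interior direction of $A$, and
\[
x+Nq+N\delta\in L\quad\text{for all large }N.
\]

For large $N$ and $0\le i\le N$, we have $x+Nq+i\delta\ge\ell$. Indeed, the coordinates in $\Phi_=$ agree with $\ell$. Those in $\Phi_\uparrow$ are at least those of $\ell$ for $i=0$ and increase with $i$. Those in $\Phi_\infty$ are at least $N$ minus a constant. By monotonicity of $M^*$, each of these labels with $i<N$ is related by $M^*$ to the next one. Hence $x+Nq\in L\subseteq Y_k$, a contradiction. This proves \cref{prop:rec-stable}.\qed

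\section{Invariants and decidability}\label{sec:decide}

By \cref{lem:base,prop:rec-tame,prop:rec-stable}, every language in $\cK$ is tame and stable.

\begin{proof}[Proof of \cref{thm:invariant}]
Add a new terminal $z_X$ to each language $W_X$. Call a set $Z$ of labels monotone if it is closed under adding vectors $(w,w)$. For such a $Z$, let $L(Z)$ be the set of labels derivable in the extended grammar when $z_X$ is interpreted as $\{(u,v)\mid(X,u,v)\in Z\}$ and the other terminals by $I$. Then $L(Z)$ is monotone, $Z\subseteq L(Z)=L(L(Z))$, and $L(Z)$ is tame if $Z$ is.

We maintain semilinear sets $Z$ and $S$, with $Z$ monotone and $L(Z)\subseteq S$. Initially $Z=\emptyset$, and $S$ consists of all labels $(X,u,v)$ with $X\neq X_0$ or $(u,v)\in Y$.

Suppose that $k=\dim(S\setminus Z)\ge0$. The set $E=L(Z)\setminus Z$ is tame and has dimension at most $k$. Put $S'=S\cap(Z\cup\overline E)$, a semilinear superset of $L(Z)$. Apply stability to the languages of the extended grammar, with the new terminals interpreted by $L(Z)$. This yields a monotone semilinear $Z'\supseteq L(Z)$ with $L(Z')\subseteq S'$. The set $S'\setminus Z'$ is semilinear, disjoint from $E$, and contained in both $\overline E$ and $S\setminus Z$. By \cref{lem:dim}, its dimension is less than $k$. Continue with $Z'$ and $S'$.

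Eventually $Z=L(Z)=S$. Then $J(X)=\{(u,v)\mid(X,u,v)\in Z\}$ is as required.
\end{proof}

\begin{proof}[Proof of \cref{thm:control}]
The algorithm is recursive in the expression for $W$. For finite $W$, the question is a Presburger sentence. For an added counter, the proof of \cref{lem:base} reduces it to the language without that counter.

For $W=\Gen(X_0)$, we run two procedures in parallel. The first enumerates the words $w\in W$, which is possible for all languages in $\cK$, and looks for one with $I(w)\not\subseteq Y$. The second enumerates the monotone semilinear extensions $J$ of $I$ with $J(X_0)\subseteq Y$. It checks the inclusions $J(W_X)\subseteq J(X)$ by recursive calls. If they all hold, then $I(\Gen(X))\subseteq J(X)$ for all $X$ by induction on derivations, so the answer is positive. By \cref{thm:invariant}, one of the two procedures terminates.
\end{proof}

\begin{proof}[Proof of \cref{cor:monus}]
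Encode the states of the VASS by one counter each, with a single token marking the current state. The transitions labeled by a letter $a$ then form a monotone semilinear relation $I(a)$. By \cref{thm:control}, we can decide whether $I(W)$ meets a given semilinear set of pairs of configurations. This covers classical semantics.

For monus semantics we use the characterization of~\cite[Section~3]{Monus}. A path takes a monus counter from $v$ to $w$ if and only if it does so classically, or it classically takes the counter from some $v'\ge v$ to $w$ and passes through $0$. Replace each counter by two classical counters and a bit in the state. The bit is initially unset and can be set at the end of any transition. Updates go to the first counter before it is set and to the second afterwards. The first alternative says that the bit stays unset and the first counter goes from $v$ to $w$. The second says that the bit ends up set, the first counter goes from some $v'\ge v$ to $0$, and the second goes from $0$ to $w$. These are semilinear conditions on the endpoints of a classical run with the same label.
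\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
If $\Gamma^-$ has an induced $C_4$ or $P_4$, undecidability is shown in~\cite{Zetzsche}. Otherwise, we construct an expression for $W_\Gamma\in\cK$ by induction on the number of vertices. Then \cref{cor:monus}, applied to a VASS without counters, gives the algorithm. Note that $\cK$ contains the regular languages and is closed under union, concatenation and substitution, since these are special cases of recursion.

For the empty graph, $W_\Gamma=\{\varepsilon\}$. Suppose next that $\Gamma$ is a disjoint union of non-empty graphs $\Gamma_1$ and $\Gamma_2$. Then $\MM\Gamma$ is the free product of $\MM\Gamma_1$ and $\MM\Gamma_2$. So a word is in $W_\Gamma$ if and only if it can be erased by repeatedly deleting factors in $W_{\Gamma_1}\cup W_{\Gamma_2}$. Considering the last deletion shows that $W_\Gamma=\Gen(X)$, where $W_X$ is obtained from $W_{\Gamma_1}\cup W_{\Gamma_2}$ by substituting $XxX$ for each letter $x$.

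Finally, suppose that $\Gamma$ is non-empty and connected. By a theorem of Wolk~\cite{Wolk}, a connected graph without an induced $C_4$ or $P_4$ has a vertex $v$ that is adjacent to all other vertices. Let $\Gamma'$ be $\Gamma$ without $v$. Then $\MM\Gamma$ is $\MM\Gamma'\times\Z$ if $v$ has a loop, and $\MM\Gamma'\times\B$ otherwise. Let $W$ be obtained from $W_{\Gamma'}$ by inserting the letters $a_v,\bar a_v$ arbitrarily. It is in $\cK$ by substitution and concatenation. Give $a_v$ weight $1$, $\bar a_v$ weight $-1$, and all other letters weight $0$. Then $W_\Gamma$ is $W\cap Z_\omega$ in the first case and $W\cap B_\omega$ in the second.
\end{proof}

\end{document}
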